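\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\bb}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mass}{\mathbf{M}}

\title{Homology manifolds of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed oriented homology $n$-manifold carries a geodesic metric of finite Hausdorff $n$-measure in which it is rectifiable and its fundamental class is an integral current. If it is homotopy equivalent to a smooth manifold $M$, then it is a limit of Riemannian metrics on $M$, without loss of volume, in the measured Gromov--Hausdorff and intrinsic flat senses.

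As a consequence, in dimensions $n\ge6$ every value of Quinn's index is attained by such a limit of Riemannian spheres. This gives an answer to Quinn's question on geometric limit processes that produce exotic homology manifolds. We also construct Euclidean neighborhood retracts that have infinite volume in every metric.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
A homology $n$-manifold is a Euclidean neighborhood retract (ENR) with the local homology groups of $\R^n$. Quinn \cite{quinn87} attached to each connected homology manifold an index in $1+8\Z$. In dimensions $n\ge4$ it equals $1$ exactly when the space is resolvable, that is, a cell-like image of a manifold. Bryant--Ferry--Mio--Weinberger \cite{bfmw} showed that all other values occur when $n\ge6$. The resulting \emph{exotic} homology manifolds have no point with a Euclidean neighborhood.

\medskip Quinn \cite[Problem 2.1]{quinn06} asked whether there are ``differential-geometric conditions or processes that give exotic homology manifold limits''. The known results lie at two extremes. A finite-dimensional Gromov--Hausdorff limit of manifolds with a common contractibility function is always resolvable; see Grove--Petersen--Wu \cite{gpw} and also \cite{alattar-tadman}. Without such a condition, very general geodesic spaces are limits of Riemannian metrics on a fixed manifold by work of Ferry--Okun \cite{ferry-okun}. That convergence says nothing about volume, which may disappear completely, as shown by Ivanov \cite{ivanov}.

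\medskip For a limit process that retains the volume, one first needs a metric of finite Hausdorff $n$-measure on the limit. By Szpilrajn's theorem \cite{szpilrajn}, every compactum of topological dimension $n$ has a metric of Hausdorff dimension $n$. Finiteness of $\Ha^n$ is a further topological restriction, characterized for $n=1$ by Eilenberg--Harrold \cite{eilenberg-harrold}. In analysis on generalized manifolds it is taken as a hypothesis, see e.g.\ \cite{heinonen-rickman}. To our knowledge, it was not known whether a single exotic homology manifold satisfies it.

\medskip In this paper we show that all closed oriented homology manifolds do, and that the volume can be carried by an integral current. The following notion was introduced for manifolds by Basso--Marti--Wenger \cite{bmw}; see also \cite{marti-soultanis}.

\begin{definition}\label{def:class}
Let $X$ be a closed oriented homology $n$-manifold with a metric. A metric fundamental class of $X$ is an integral $n$-current $T$ in $X$ such that $\partial T=0$, $\|T\|\le C\Ha^n$ for some $C$, and
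\[
\varphi_\#T=\deg(\varphi)\bb{N}
\]
for all Lipschitz maps $\varphi$ from $X$ to closed oriented Riemannian $n$-manifolds $N$.
\end{definition}

\subsection{Main results}
Closed manifolds and homology manifolds are assumed to be connected, and metrics are required to induce the given topology. Homology manifolds of dimension at most two are manifolds, so we take $n\ge3$.

\begin{theorem}\label{thm:main}
Every closed oriented homology $n$-manifold $X$ has a geodesic metric $d$ with the following properties.
\begin{enumerate}
\item $\Ha^n(X)<\infty$, and $X$ is $n$-rectifiable.
\item $X$ has a metric fundamental class $T$ with $\|T\|=\Ha^n$ and $\spt T=X$.
\end{enumerate}
\end{theorem}

The proof does not use local contractibility. It also applies to finite-dimensional metrizable cohomology manifolds that are not ENRs.

\begin{theorem}\label{thm:limit}
Suppose in addition that $X$ is homotopy equivalent to a closed smooth $n$-manifold $M$, oriented accordingly. Then $d$ can be chosen so that there are Riemannian metrics $g_k$ on $M$ and isometric embeddings of $(X,d)$ and $M_k=(M,g_k)$ into $l^\infty$ for which
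\begin{enumerate}
\item $M_k\to X$ in the Hausdorff distance;
\item $\vol_{g_k}$ converges weakly to the measure $\Ha^n$ on $X$, and $\vol(M_k)\to\Ha^n(X)$;
\item $\bb{M_k}\to T$ in the flat distance.
\end{enumerate}
The metrics $g_k$ can be taken to have negative Ricci curvature.
\end{theorem}

In particular, $M_k$ converges in the intrinsic flat sense of Sormani--Wenger \cite{sormani-wenger} to an integral current space whose completion is $X$.

\begin{corollary}\label{cor:exotic}
Let $n\ge6$ and $i\in1+8\Z$. Some sequence of Riemannian metrics on $S^n$, with uniformly bounded diameter and volume, converges as in Theorem \ref{thm:limit} to a rectifiable homology $n$-manifold of index $i$.
\end{corollary}

\begin{proof}
By \cite{bfmw} there is a closed homology $n$-manifold of index $i$ that is homotopy equivalent to $S^n$. Apply Theorems \ref{thm:main} and \ref{thm:limit}.
\end{proof}

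Quinn's question is open-ended, and Corollary \ref{cor:exotic} answers it for convergence without loss of volume. We obtain no lower curvature bound, and we do not know whether an exotic homology manifold can be a collapsed limit under a lower Ricci bound.

\medskip The hypothesis on local homology in Theorem \ref{thm:main} cannot be dropped, even for locally contractible spaces with the homotopy type of a manifold.

\begin{theorem}\label{thm:example}
For every $n\ge2$ there is a compact $n$-dimensional ENR, homotopy equivalent to $S^2\times(S^1)^{n-2}$, that has infinite Hausdorff $n$-measure in every metric.
\end{theorem}

\subsection{Outline}
We obtain $d$ as a limit of length metrics on polyhedra $K_k$, pulled back by monotone maps $X\to K_k$ with smaller and smaller fibers. The task is to pass from $K_k$ to $K_{k+1}$ with almost no increase in volume or distances.

\medskip In Section \ref{sec:monotone} we construct monotone maps from $X$ onto nerves. This is a variant of theorems of Walsh \cite{walsh} and Bryant--Ferry--Mio \cite{bfm}, for which we give a direct proof. Section \ref{sec:volume} produces a fine nerve in which the number of simplices over each top simplex of $K_k$ equals the degree. The use of Hopf's theorem to reduce multiplicity to degree is due to White \cite{white}, and it is applied to nerves of metric manifolds by Marti--Soultanis \cite{marti-soultanis}. Those arguments take place in Euclidean balls of the source. Since $X$ may contain none, we work with \v Cech cohomology.

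\medskip In Section \ref{sec:distance} we correct the distances by changing the map near a graph, in the spirit of \cite{ferry-okun,ivanov}. This costs no volume because $n\ge3$. Theorems \ref{thm:main} and \ref{thm:limit} are proved in Sections \ref{sec:metric} and \ref{sec:riemannian}, and Theorem \ref{thm:example} in Appendix \ref{sec:example}.

\section{Preliminaries}

\subsection{Homology manifolds}
Cohomology is \v Cech cohomology, with integer coefficients unless stated otherwise. A \emph{domain} is a non-empty connected open set. Until the appendix, $n\ge3$ and $X$ is a closed oriented homology $n$-manifold. We fix an auxiliary metric $d_X$ to measure the size of subsets of $X$.

By Poincar\'e duality \cite[Chapter V]{bredon}, $X$ has the following property, which is all that the proof of Theorem \ref{thm:main} uses.
\begin{itemize}
\item[(H)] $X$ is a locally connected continuum of dimension $n$, $H^n(X)=\Z$, and $H^n_c(U)\to H^n(X)$ is an isomorphism for every domain $U\subset X$.
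\end{itemize}
A \emph{network} is a connected finite union of arcs in $X$. Networks have dimension one.

\begin{lemma}\label{lem:arcs}
Let $U\subset X$ be a domain and let $A\subset X$ be closed with $\dim A\le1$.
\begin{enumerate}
\item $U\setminus A$ is a domain and is dense in $U$. Each finite subset of $U\setminus A$ lies in a network in $U\setminus A$.
\item If $F\subset U\setminus A$ is compact and $y\in U$, then some continuum in $U$ contains $F\cup\{y\}$ and meets $A$ at most in $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
The groups $H^{n-1}_c(U\cap A)$ and $H^n_c(U\cap A)$ vanish, so $H^n_c(U\setminus A)\cong\Z$. By (H), $U\setminus A$ has exactly one component. Applying this to smaller domains gives density. Domains are arcwise connected, and (1) follows.

For (2), take domains $U=N_0\supset N_1\supset\cdots$ shrinking to $y$, points $y_i\in N_i\setminus A$, and paths from $y_i$ to $y_{i+1}$ in $N_i\setminus A$. Add these paths and $y$ to a continuum in $U\setminus A$ containing $F\cup\{y_0\}$.
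\end{proof}

We use Hopf's extension theorem in the following form, cf.\ \cite[Chapter VIII]{hurewicz-wallman}. It holds because $K(\Z,n-1)$ can be built from $S^{n-1}$ with cells of dimension at least $n+1$.

\begin{theorem}\label{thm:hopf}
Let $B\subset A$ be compact metric spaces with $\dim A\le n$, let $g\colon B\to S^{n-1}$ be continuous, and let $s$ generate $H^{n-1}(S^{n-1})$. Every class in $H^{n-1}(A)$ that restricts to $g^*s$ is the pullback of $s$ under an extension $A\to S^{n-1}$ of $g$.
\end{theorem}

\subsection{Polyhedra and degree}
A \emph{polyhedron} $K$ is a compact connected polyhedron of dimension at most $n$ in a Euclidean space, with its induced length metric $d_K$. Given a triangulation, $\lambda_v$ denotes the barycentric coordinate of a vertex $v$, and $\st v=\{\lambda_v>0\}$ is its open star. The \emph{carrier} of a point is the smallest simplex containing it. A continuous map $f\colon X\to K$ is \emph{monotone} if its fibers are non-empty and connected. Preimages of connected sets are then connected.

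Let $f\colon X\to K$ be continuous, let $\sigma$ be an oriented $n$-simplex, and let $V\subset X$ be open with $f(\partial V)\cap\inte\sigma=\varnothing$. The degree $\deg(f,V,\sigma)$ is the image of the generator under
\[
H^n_c(\inte\sigma)\to H^n_c(V\cap f^{-1}(\inte\sigma))\to H^n(X)=\Z.
\]
It is unchanged by homotopies that keep $\partial V$ out of $\inte\sigma$. The chain
\[
f_*[X]=\sum_\sigma\deg(f,X,\sigma)\,\sigma
\]
is the cycle that corresponds to $f^*$ under $Z_n(K)=H_n(K)=\operatorname{Hom}(H^n(K),\Z)$. It is therefore natural in $K$ and depends only on the homotopy class of $f$.

\begin{definition}
A model of $X$ is a triangulated polyhedron $K$ with a cover of $X$ by domains $U_v$, indexed by the vertices of $K$, such that
\begin{itemize}
\item[(a)] vertices whose domains have a common point span a simplex;
\item[(b)] $U_v\cap U_w\ne\varnothing$ for every edge $vw$.
\end{itemize}
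The size of the model is $\max_v\diam U_v$.
\end{definition}

A continuous map $h\colon X\to K$ is \emph{subordinate} to the model if $h^{-1}(\st v)\subset U_v$ for all $v$. Partitions of unity give such maps. By (a), $h(x)$ and $v$ lie in a common simplex whenever $x\in U_v$, and any two subordinate maps are linearly homotopic. We call $h_*[X]$ the \emph{cycle of the model}.

\subsection{Metric currents}\label{sec:currents}
We use the integral currents of Ambrosio--Kirchheim \cite{ak}. The mass measure of $T$ is $\|T\|$ and its total mass is $\mass(T)$. The mass measure of an integral $n$-current is concentrated on an $n$-rectifiable set, and $\|\varphi_\#T\|\le\varphi_*\|T\|$ for $1$-Lipschitz $\varphi$. In a compact space, a sequence of integral cycles of bounded mass has a subsequence converging weakly to an integral cycle \cite[Theorems 5.2 and 8.5]{ak}. Mass is lower semicontinuous under this convergence.

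A simplicial cycle $z=\sum m_\sigma\sigma$ in a polyhedron is an integral cycle with $\mass(z)=\sum|m_\sigma|\Ha^n(\sigma)$. The homotopy formula \cite[Proposition 3.3]{bmw} has two standard consequences. First, the pushforward of $z$ under a Lipschitz map to a polyhedron or a closed $n$-manifold is the cycle given by the induced map on $H_n$. Second, if $T$ is an integral $n$-cycle in $l^\infty$ and $\varphi\colon\spt T\to l^\infty$ is $1$-Lipschitz and moves points by at most $r$, then $T-\varphi_\#T$ bounds an integral current of mass at most $C(n)\,r\mass(T)$.

\section{Monotone maps}\label{sec:monotone}
The aim of this section is to replace the subordinate maps of a model by a monotone map.

\begin{proposition}\label{prop:monotone}
Let $(K,\{U_v\})$ be a model of $X$. There is a monotone map $f\colon X\to K$, homotopic to the subordinate maps, such that for each $x\in X$ there is a vertex $v$ with $x\in U_v$ and $f(x)\in\overline{\st v}$. In particular, the fibers of $f$ have diameter at most three times the size of the model.
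\end{proposition}

We first show that a model can be subdivided along an edge.

\begin{lemma}\label{lem:bisect}
Let $(K,\{U_v\})$ be a model and let $K^+$ be the stellar subdivision of $K$ at the midpoint $m$ of an edge $ab$. There is a model $(K^+,\{U_v^+\})$ with $U^+_m\subset U_a$ and $U_v^+\subset U_v$ for $v\ne m$.
\end{lemma}

\begin{proof}
It suffices to find continua $C_m\subset U_a$ and $C_v\subset U_v$ that cover $X$ and satisfy (a) and (b) for $K^+$, since we can then take small connected neighborhoods.

Choose domains $O_v$ with $\overline{O_v}\subset U_v$ that still cover $X$ and satisfy (b). Cover $\overline{O_a}\cap\overline{O_b}$ by finitely many domains that meet this set and have closure in $U_a\cap U_b$. Let $W$ be their union. Next cover $\overline{O_a}\setminus W$ by finitely many domains that meet it and have closure in $U_a\setminus\overline{O_b}$, and let $W_a$ be their union. Define $W_b$ in the same way with $a$ and $b$ exchanged. We may assume that $\overline{W_a}\cap\overline{W_b}=\varnothing$.

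Let $\mathcal D$ be the finite family consisting of the $O_v$ and the domains just chosen. By Lemma \ref{lem:arcs}(1) there are pairwise disjoint networks $\Gamma,\Gamma_a\subset O_a$ and $\Gamma_b\subset O_b$ with the following property: $\Gamma$ and $\Gamma_a$ meet every member of $\mathcal D$ that meets $O_a$, and $\Gamma_b$ meets every member that meets $O_b$. Put
\[
C_m=\overline W\cup\Gamma,\qquad C_a=\overline{W_a}\cup\Gamma_a,\qquad C_b=\overline{W_b}\cup\Gamma_b.
\]
These are continua and they cover $O_a\cup O_b$. The sets $C_a$ and $C_b$ are disjoint, and both meet $C_m$.

For each edge $cw$ of $K$ with $c\notin\{a,b\}$, choose a point $x_{cw}\in(O_c\cap O_w)\setminus\Gamma$, lying on $\Gamma_w$ if $w\in\{a,b\}$. For each triangle $abc$ of $K$, choose a point $y_c\in\Gamma\cap O_c$, with different points for different $c$. For $c\notin\{a,b\}$, Lemma \ref{lem:arcs}(2) gives a continuum $C_c\subset U_c$ containing $\overline{O_c}\setminus O_a$ and the points $x_{cw}$, such that $C_c\cap\Gamma=\{y_c\}$ if $abc$ is a triangle and $C_c\cap\Gamma=\varnothing$ otherwise. The continua now cover $X$ and satisfy (b).

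To check (a), let $\tau$ be a set of vertices whose continua contain a point $x$. It does not contain both $a$ and $b$. If $m\notin\tau$, then $\tau$ spans a simplex of $K$, hence one of $K^+$. Suppose that $m\in\tau$. If $x\in\overline W\subset U_a\cap U_b$, then $(\tau\setminus\{m\})\cup\{a,b\}$ spans a simplex of $K$. The same holds if $x\in\Gamma$, because then $\tau\setminus\{m,a,b\}$ is empty or consists of one vertex $c$ with $x=y_c$. In both cases $\tau$ spans a simplex of $K^+$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:monotone}]
We may assume that $K$ is not a point. Apply Lemma \ref{lem:bisect} repeatedly, always to a longest edge. Each new edge is at most $\sqrt3/2$ times as long as the bisected one. We thus obtain models $(K^i,\{U^i_v\})$, starting with the given one, whose meshes $\mu_i$ decrease to $0$. Induction on $j\ge i$ shows that for each vertex $w$ of $K^j$ there is a vertex $v$ of $K^i$ with
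\begin{equation}\label{eq:ancestor}
w\in\st(v,K^i)\quad\text{and}\quad U^j_w\subset U^i_v.
\end{equation}
Let $f^i$ be subordinate to the $i$-th model. By \eqref{eq:ancestor}, $d_K(f^i,f^j)\le3\mu_i$ for $j\ge i$. Hence $f^i$ converges uniformly to a map $f$, and $d_K(f(x),v)\le4\mu_i$ for $x\in U^i_v$. In particular, $f$ is surjective.

The simplicial map $K^{i+1}\to K^i$ that sends $m$ to $a$ is homotopic to the identity and takes subordinate maps to subordinate maps. So all $f^i$ are homotopic to each other and to $f$.

Let $y\in K$. The simplices of $K^i$ that meet the closed ball of radius $4\mu_i$ about $y$ form a connected subcomplex. By (b), the union of the $U^i_v$ over its vertices is connected. This union contains $f^{-1}(y)$, and its image lies within $9\mu_i$ of $y$. Thus every neighborhood of $f^{-1}(y)$ contains a connected set containing $f^{-1}(y)$, so the fiber is connected.

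Finally, given $x$, choose $w_j$ with $x\in U^j_{w_j}$. Then $w_j\to f(x)$, and \eqref{eq:ancestor} with $i=0$ gives the required vertex $v$. Two vertices whose closed stars meet are joined by at most two edges, so the bound on the fibers follows from (b).
\end{proof}

\section{Control of the volume}\label{sec:volume}
Throughout this section, $K$ is a triangulated polyhedron and $f\colon X\to K$ is monotone. We orient the $n$-simplices so that $f_*[X]=\sum m_\sigma\sigma$ with all $m_\sigma\ge0$.

\begin{proposition}\label{prop:volume}
For each $\delta>0$ there are a model $(L,\{U_w\})$ of size less than $\delta$ and a simplicial map $\pi\colon L\to K$ with the following properties.
\begin{enumerate}
\item If $x\in U_w$, then $\pi(w)$ is a vertex of the carrier of $f(x)$. In particular, $\pi$ maps the cycle of the model to $f_*[X]$.
\item Each $n$-simplex $\sigma$ of $K$ is the image of exactly $m_\sigma$ simplices of $L$. These have coefficient $\pm1$ in the cycle of the model.
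\end{enumerate}
\end{proposition}

We begin by concentrating the degree of $f$ in prescribed domains.

\begin{lemma}\label{lem:concentrate}
Let $V_j\subset f^{-1}(\inte\sigma_j)$ be domains with disjoint closures, where each $n$-simplex $\sigma$ occurs $m_\sigma$ times among the $\sigma_j$. There is a continuous map $g\colon X\to K$ such that $g(x)$ lies in the carrier of $f(x)$ for all $x$, the complement of $\bigcup_jV_j$ is mapped into the $(n-1)$-skeleton, and $\deg(g,V_j,\sigma_j)=1$ for all $j$.
\end{lemma}

\begin{proof}
Put $g=f$ on the preimage of the $(n-1)$-skeleton. Fix an $n$-simplex $\sigma$ and write $A=f^{-1}(\sigma)$, $B=f^{-1}(\partial\sigma)$ and $A'=A\setminus\bigcup_jV_j$. As $f$ is monotone, $A\setminus B$ is a domain. By (H), the middle arrow in the exact sequence
\[
H^{n-1}(A',B)\to H^n(A,A')\to H^n(A,B)\to H^n(A',B)
\]
is the sum map $\Z^{m_\sigma}\to\Z$.

Let $s$ be the positive generator of $H^{n-1}(\partial\sigma)$. The coboundary of $f^*s\in H^{n-1}(B)$ in $H^n(A,B)$ is $m_\sigma$, which is the image of $e=(1,\dots,1)$. Its image in $H^n(A',B)$ therefore vanishes, and $f^*s$ extends to a class $\alpha\in H^{n-1}(A')$. The coboundary of $\alpha$ in $H^n(A,A')$ differs from $e$ by an element of the kernel of the sum map. After correcting $\alpha$ by a class from $H^{n-1}(A',B)$, this coboundary equals $e$.

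By Theorem \ref{thm:hopf}, $f|_B$ extends to $g\colon A'\to\partial\sigma$ with $g^*s=\alpha$. Extend $g$ to a map $A\to\sigma$ by Tietze's theorem. Its degrees on the $V_j\subset A$ are the entries of $e$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:volume}]
Apply Lemma \ref{lem:concentrate} with $\diam V_j<\delta$. The open sets $G_v=\{\lambda_v\circ g>1/(n+2)\}$ cover $X$. For each $j$, the set $\overline{V_j}\cap\bigcap_{v\in\sigma_j}\overline{G_v}$ is a compact subset of $V_j$. Choose a continuum $C_j\subset V_j$ containing it.

Since $X$ is locally connected and $\dim X=n$, there is a finite cover $\mathcal U$ of $X$ by domains of diameter less than $\delta$ that refines $\{G_v\}$ and has multiplicity at most $n+1$. Let $\mathcal U_j$ be the set of members whose closure meets $C_j$. We take $\mathcal U$ so fine that these members lie in $V_j$. Label each member of $\mathcal U$ by a vertex $v$ such that it lies in $G_v$. The labels in $\mathcal U_j$ are vertices of $\sigma_j$.

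Choose a domain $B_j$ with $C_j\subset B_j\subset V_j$ that meets only members of $\mathcal U_j$. Replace $\mathcal U_j$ by the $n+1$ domains
\[
U_{j,v}=B_j\cup\bigcup\{U\in\mathcal U_j: U\text{ has label }v\},\qquad v\text{ a vertex of }\sigma_j,
\]
and give $U_{j,v}$ the label $v$. Let $L$ be the nerve of the resulting indexed cover, and let $\pi$ send each vertex to its label.

A point of $B_j$ lies exactly in the sets $U_{j,v}$, which span an $n$-simplex $\tau_j$ of $L$. A point $x$ outside $\bigcup_jB_j$ lies in at most $n+1$ of the new sets, and $x\in G_v$ for each of their labels $v$. These labels are vertices of the carrier of $g(x)$, hence of the carrier of $f(x)$. It follows that $\dim L\le n$, that $\pi$ is simplicial, and that (1) holds.

Suppose that all vertices of an $n$-simplex occur as labels at a point $x\notin\bigcup_jB_j$. Then $g(x)$ is interior to that simplex, so $x\in V_j$ for some $j$, and then $x\in C_j$. This is a contradiction. Hence the $\tau_j$ are the only simplices mapped onto $n$-simplices.

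Let $h\colon X\to L$ be subordinate. The linear homotopy from $\pi\circ h$ to $g$ keeps the complement of $\bigcup_jV_j$ in the $(n-1)$-skeleton. Orienting $\tau_j$ by $\pi$, we get
\[
\deg(h,X,\tau_j)=\deg(\pi\circ h,V_j,\sigma_j)=\deg(g,V_j,\sigma_j)=1.\qedhere
\]
\end{proof}

\section{Control of distances}\label{sec:distance}
The length metric pulled back by the map $\pi$ of Proposition \ref{prop:volume} has the right volume, but its distances may be much too large. The next result repairs this.

\begin{proposition}\label{prop:distance}
Let $f\colon X\to K$ be a monotone map to a polyhedron and let $\epsilon>0$. There are a triangulation $K_1$ of $K$, with mesh $\mu$, and $\delta>0$ such that the following holds.

Let $(L,\{U_w\})$ be a model of size less than $\delta$, and let $\eta>0$. Suppose that $\pi\colon L\to K$ maps each simplex affinely into a simplex of $K_1$ and that $d_K(f(x),\pi(w))\le2\mu$ for $x\in U_w$. Then there are a PL embedding of $L$ in a Euclidean space, with induced length metric $d_L$, and a PL map $p\colon L\to K$ homotopic to $\pi$, such that
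\begin{enumerate}
\item $p(L)$ is $\epsilon$-dense and $0\le d_L(y,y')-d_K(p(y),p(y'))\le\epsilon$ for all $y,y'\in L$;
\item $d_K(p(y),f(x))\le\epsilon$ whenever $x\in U_w$ and $y\in\overline{\st w}$;
\item $\Ha^n(\pi(\tau))\le\Ha^n(\tau)\le\Ha^n(\pi(\tau))+\eta$ for each $n$-simplex $\tau$ of $L$.
\end{enumerate}
\end{proposition}

If $K$ is a point, it suffices to scale down $L$. Otherwise, fix a triangulation $K_0$ of $K$ with mesh $\epsilon_0$, small in terms of $\epsilon$ and $n$. In this section $C$ denotes constants that depend only on $n$.

\begin{lemma}\label{lem:triangulation}
There are subdivisions $K_1$ of $K_0$ of arbitrarily small mesh in which any two vertices $v,v'$ are joined by an edge path of length at most $d_K(v,v')+C\epsilon_0$. Moreover, the vertices can be given $n+1$ colors so that adjacent vertices have different colors.
\end{lemma}

\begin{proof}
Join each pair of vertices of $K_0$ by a path that is shortest up to an error $\epsilon_0$ and consists of segments in simplices of $K_0$. Join each endpoint of such a segment to a vertex of its carrier by a further segment.

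A segment becomes an edge path after stellar subdivision at its endpoints and at the points where its carrier changes. Do this for all the segments in turn. Every new vertex lies on one of them, so it is joined to a vertex of $K_0$ by an edge path of length at most $2\epsilon_0$.

Let $K_1$ be an iterated barycentric subdivision of the result. The edges of the $i$-th subdivision have length at most $(n/(n+1))^i\epsilon_0$. So each vertex of $K_1$ is joined to a vertex of $K_0$ by an edge path of length at most $(n+2)\epsilon_0$, which gives the first claim. For the second, color each barycenter in the last subdivision by the dimension of its simplex.
\end{proof}

Fix such a $K_1$ with mesh $\mu\le\epsilon_0$, so small that each closed ball of radius $(6n+10)\mu$ lies in an open star of $K_0$. Let $L$ and $\pi$ be as in Proposition \ref{prop:distance}.

\begin{lemma}\label{lem:graph}
If $\delta$ is small enough, depending only on $f$ and $K_1$, then there are a subgraph $G$ of the $1$-skeleton of $L$ containing all vertices and a simplicial map $\rho$ from $G$ onto the $1$-skeleton of $K_1$ such that the preimage of each vertex is connected and
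\[
d_K(\rho(w),\pi(w))\le(6n+9)\mu\quad\text{for all vertices }w\text{ of }L.
\]
\end{lemma}

\begin{proof}
Preimages under $f$ of open stars of vertices and edges of $K_1$ are domains. We choose networks $S_v\subset f^{-1}(\st v)$ for the vertices and arcs $\beta_e\subset f^{-1}(\st v\cap\st v')$ for the edges $e=vv'$ with the following properties. The $S_v$ are pairwise disjoint, the $\beta_e$ are pairwise disjoint, $\beta_e$ meets $S_u$ if and only if $u\in e$, and $S_v$ meets $\{\lambda_v\circ f>1/2\}$. To do so, first fix distinct points at which the required intersections are to occur, and then apply Lemma \ref{lem:arcs}(1) successively.

The sets $D_v=\{\lambda_v\circ f\ge1/(n+1)\}$ are continua that cover $X$, and those of the same color are disjoint. For a continuum $F\subset X$, let $L(F)$ be the full subgraph of the $1$-skeleton of $L$ on the vertices $w$ with $U_w\cap F\ne\varnothing$. It is connected. Choose $\delta$ smaller than the distance between any two disjoint sets among the $S_v$, $\beta_e$ and $D_v$. Disjoint sets then have disjoint subgraphs.

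Set $\rho=v$ on the vertices of $L(S_v)$. For each edge $e=vv'$, take a shortest edge path in $L(\beta_e)$ from $L(S_v)$ to $L(S_{v'})$, and set $\rho=v$ on its interior vertices. At this point the fibers of $\rho$ span connected subgraphs, fibers over adjacent vertices are joined by an edge, and $d_K(\rho,\pi)\le3\mu$ where $\rho$ is defined.

We extend $\rho$ to all vertices in $n+1$ rounds, one for each color. In a given round, for each $v$ of that color, repeatedly give an unassigned vertex of $L(D_v)$ the value of an assigned neighbor in $L(D_v)$. This exhausts $L(D_v)$, since it is connected and meets $L(S_v)$. The fibers stay connected.

The graphs $L(D_v)$ used in one round are disjoint. So each new value in $L(D_v)$ is one that was already taken in $L(D_v)$ before that round. As $\pi$ maps the vertices of $L(D_v)$ within $3\mu$ of $v$, a round increases $d_K(\rho,\pi)$ by at most $6\mu$.

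Let $G$ consist of all vertices, all edges within fibers, and one edge over each edge of $K_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:distance}]
We first construct a homotopy from $\pi|_G$ to $\rho$. By the choice of $\mu$, for each vertex $w$ of $G$ there is a vertex $\psi(w)$ of $K_0$ whose open star contains the images under $\pi$ and $\rho$ of all edges of $G$ at $w$. Thus $\psi\colon G\to K_0$ is a simplicial approximation of both maps. Passing through $\psi$ gives a PL homotopy $H\colon G\times[0,1]\to K$ from $\pi|_G$ to $\rho$. For each edge $e$, the rectangle $e\times[0,1]$ is divided into four triangles, each mapped affinely into a simplex of $K_0$.

Next we extend this homotopy over $L$. In the barycentric subdivision $L'$ of $L$, the graph $G$ is a full subcomplex. Let $s\colon L'\to[0,1]$ be the simplicial map that is $0$ on the vertices in $G$ and $1$ on the others. Form $L''$ by successive stellar subdivisions at the midpoints of the edges of $L'$ on which $s$ is not constant. Let $c\colon L''\to L'$ be the simplicial map that sends each such midpoint to the endpoint in $G$ and fixes the other vertices.

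The map $c$ sends each simplex of $L'$ into itself. Exactly one $n$-simplex of $L''$ is mapped onto each $n$-simplex of $L'$, since this is so for each single subdivision. By fullness, $c$ maps every simplex that meets $G$ into $G$. Hence
\[
r(y)=\big(c(y),\max\{0,1-2s(y)\}\big)
\]
maps $L$ to $(L\times\{0\})\cup(G\times[0,1])$, and it is affine on the simplices of $L''$. Define $p=(\pi\cup H)\circ r$. This map is PL, is homotopic to $\pi$, and equals $\rho$ on $G$.

Since $G\times[0,1]$ has dimension less than $n$, the $n$-dimensional Jacobian of $p$ satisfies
\begin{equation}\label{eq:jacobian}
\int_\tau Jp=\Ha^n(\pi(\tau))\quad\text{for each $n$-simplex $\tau$ of $L$.}
\end{equation}
The image under $p$ of a segment in a simplex of $L''$ has length at most $4\epsilon_0$. Each $y\in L$ is joined to a vertex of its carrier in $L$ by at most four such segments. Together with Lemma \ref{lem:graph}, this gives (2) with the bound $C\epsilon_0$. Also $p(L)$ contains the vertices of $K_1$.

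As the fibers of $\rho$ over vertices are connected, any two vertices $w,w'$ of $L$ are joined by a path in $G$ whose image is a shortest edge path from $\rho(w)$ to $\rho(w')$. By Lemma \ref{lem:triangulation}, any $y,y'\in L$ are therefore joined by a path, of length bounded independently of $y$ and $y'$, whose image under $p$ has length at most $d_K(p(y),p(y'))+C\epsilon_0$.

Now embed $L$ by $y\mapsto(p(y),ty)$ with $t>0$. Then $p$ is $1$-Lipschitz for the induced length metric. For small $t$, the preceding estimate gives (1), and \eqref{eq:jacobian} gives (3).
\end{proof}

\section{Construction of the metric}\label{sec:metric}
The results of the last three sections combine into the following inductive step.

\begin{proposition}\label{prop:step}
Let $f\colon X\to K$ be a monotone map to a polyhedron and let $\epsilon>0$. There are a polyhedron $L$, a monotone map $f'\colon X\to L$ and a PL map $p\colon L\to K$ such that, with $z=f_*[X]$ and $z'=f'_*[X]$,
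\begin{enumerate}
\item the fibers of $f'$ have diameter less than $\epsilon$;
\item $d_K(p\circ f',f)\le\epsilon$ and $p_*z'=z$;
\item $0\le d_L(y,y')-d_K(p(y),p(y'))\le\epsilon$ for all $y,y'\in L$;
\item $\Ha^n(\spt z')$, $\Ha^n(L)$ and $\mass(z')$ all lie between $\mass(z)$ and $\mass(z)+\epsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $K_1$ and $\delta<\epsilon/3$ from Proposition \ref{prop:distance}. Apply Proposition \ref{prop:volume} to $K_1$ to obtain $L$ and $\pi$. Propositions \ref{prop:distance} and \ref{prop:monotone} then give $d_L$, $p$ and $f'$ satisfying (1)--(3). The cycle $z'$ is the cycle of the model, so its coefficients do not depend on $\eta$.

The $n$-simplices $\tau$ with $\Ha^n(\pi(\tau))>0$ have coefficient $\pm1$ in $z'$, and the volumes of their images add up to $\mass(z)$. So (4) follows from Proposition \ref{prop:distance}(3) for small $\eta$.
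\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f_0$ be the map from $X$ to a point $K_0$. Apply Proposition \ref{prop:step} inductively, with numbers $\epsilon_k$, to obtain monotone maps $f_k\colon X\to K_k$ and $1$-Lipschitz maps $p_k\colon K_{k+1}\to K_k$. Write $d_k=d_{K_k}$ and $z_k=(f_k)_*[X]$.

We take $\epsilon_0=1$. For $k\ge1$, once $f_k$ is known, we choose $\epsilon_k\le\epsilon_{k-1}/2$ so small that
\begin{itemize}
\item[(i)] $d_k(f_k(x),f_k(x'))>6\epsilon_k$ whenever $d_X(x,x')\ge\epsilon_{k-1}$;
\item[(ii)] $K_k$ has a finite cover by sets $A_i$ for which the numbers $r_i=\diam A_i+6\epsilon_k$ are less than $1/k$ and satisfy $\sum_i\omega_n(r_i/2)^n<\Ha^n(K_k)+1/k$.
\end{itemize}
Here $\omega_n$ is the volume of the Euclidean unit ball. Both conditions can be met by compactness. By Proposition \ref{prop:step}(4), the sequences $\mass(z_k)$, $\Ha^n(K_k)$ and $\Ha^n(\spt z_k)$ converge to the same finite number $V$.

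\medskip\emph{The metric.} The functions $d_k(f_k(x),f_k(x'))$ change by at most $3\epsilon_k$ from $k$ to $k+1$. They converge uniformly to a continuous pseudometric $d$ with
\begin{equation}\label{eq:close}
|d(x,x')-d_k(f_k(x),f_k(x'))|\le6\epsilon_k.
\end{equation}
By (i), $d$ separates points, so it is a metric inducing the topology of $X$. It is geodesic, because $(X,d)$ is a Gromov--Hausdorff limit of compact geodesic spaces. Pulling back the covers in (ii) gives $\Ha^n(X)\le V$.

As $l\to\infty$, the maps $p_k\circ\dots\circ p_{l-1}\circ f_l$ converge uniformly to a $1$-Lipschitz map $P_k\colon(X,d)\to K_k$. It satisfies $d_k(P_k,f_k)\le2\epsilon_k$ and $(P_k)_*[X]=z_k$. By \eqref{eq:close}, we can embed $X$ and all $K_k$ isometrically in $l^\infty$ so that $f_k$ and $P_k$ converge uniformly to the inclusion of $X$. The union of these spaces is compact.

\medskip\emph{The current.} A subsequence of $z_k$ converges weakly to an integral cycle $T$ with $\spt T\subset X$ and $\mass(T)\le V$. Let $\varphi\colon X\to N$ be Lipschitz, where $N$ is a polyhedron or a closed oriented Riemannian $n$-manifold. Since $N$ is a Lipschitz neighborhood retract in a Euclidean space, $\varphi$ has a Lipschitz extension $\bar\varphi$ to a neighborhood of $X$ in $l^\infty$. For large $k$ the map $\bar\varphi\circ f_k$ is homotopic to $\varphi$, and so $\bar\varphi_\#z_k=\varphi_*[X]$. Hence
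\begin{equation}\label{eq:degree}
\varphi_\#T=\varphi_*[X].
\end{equation}
This is the degree identity of Definition \ref{def:class}. It also gives $(P_k)_\#T=z_k$.

\medskip\emph{The mass measure.} Let $\nu_k$ be the restriction of $\Ha^n$ to $\spt z_k$, and let $\nu$ be either $\|T\|$ or the measure $\Ha^n$ on $X$. The map $P_k$ is $1$-Lipschitz, pushes $T$ to $z_k$, and therefore covers $\spt z_k$. So $(P_k)_*\nu\ge\nu_k$ in both cases. Since $\nu(X)\le V$ and $\nu_k(K_k)\to V$, the total mass of $(P_k)_*\nu-\nu_k$ tends to $0$. On the other hand, $(P_k)_*\nu\to\nu$ weakly. Thus $\nu_k\to\nu$ weakly in both cases, and $\|T\|=\Ha^n$ has total mass $V$.

It follows that $X$ is $n$-rectifiable. Finally, each domain has dimension $n$ by (H), and so has positive $\Ha^n$-measure by \cite{szpilrajn}. Hence $\spt T=X$.
\end{proof}

\section{Approximation by Riemannian manifolds}\label{sec:riemannian}
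Throughout this section, $M$ is a closed oriented smooth $n$-manifold with a smooth triangulation. We use Walsh's theorem \cite{walsh}: a map from a compact connected PL manifold of dimension at least three to a polyhedron is homotopic to a monotone map if it is surjective on fundamental groups.

\begin{proposition}\label{prop:smooth}
Let $f\colon M\to K$ be a map to a polyhedron that is surjective on fundamental groups, and let $\epsilon>0$. There are a Riemannian metric $g$ on $M$ and a map $q\colon M\to K$, homotopic to $f$ and with $\epsilon$-dense image, such that
\[
0\le d_g(y,y')-d_K(q(y),q(y'))\le\epsilon\quad\text{and}\quad\vol(M,g)\le\mass(f_*[M])+\epsilon.
\]
\end{proposition}

\begin{proof}
We may assume that $K$ is not a point and that $f$ is monotone. Take $K_1$, $\mu$ and $\delta$ from Proposition \ref{prop:distance}, applied to $M$ and $\epsilon/2$. Apply Lemma \ref{lem:concentrate} to $K_1$, choosing the $V_j$ to be interiors of PL balls.

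The resulting maps $\partial V_j\to\partial\sigma_j$ have degree one, so they are homotopic to PL homeomorphisms. Carry out these homotopies in collars inside $V_j$, and map the remaining smaller balls onto the $\sigma_j$ by PL homeomorphisms. Outside these balls the map has values in the $(n-1)$-skeleton, and there we replace it by a close PL approximation relative to the boundary spheres. This gives a PL map $\pi\colon M\to K$ homotopic to $f$, with
\[
d_K(\pi,f)\le3\mu/2\quad\text{and}\quad\int_MJ\pi=\mass(f_*[M]).
\]
A suitable fine triangulation $L$ of $M$, with the cover by open stars, is a model to which Proposition \ref{prop:distance} applies. We obtain a piecewise flat metric $g_0$ on $M$ and a map $q$ that satisfy the claim with $\epsilon/2$.

It remains to smooth $g_0$. Subdivide so that $g_0$ is flat on each simplex, and choose a smooth metric $\hat g\ge g_0$. Let $g=\chi g_0+(1-\chi)\hat g$, where $\chi\colon M\to[0,1]$ is smooth and supported in the interiors of the $n$-simplices. Then $g$ is smooth and $g_0\le g\le\hat g$. As $\chi$ increases to $1$ on these interiors, the volumes converge to that of $g_0$.

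Every polygonal path can be approximated in length by one with the same endpoints that meets the $(n-1)$-skeleton in a finite set. So the distances converge to those of $g_0$, and they do so uniformly by equicontinuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
We keep the notation of Section \ref{sec:metric}. Let $h\colon M\to X$ be a homotopy equivalence. Since $f_k$ is monotone, preimages of open stars are domains, so every edge loop in $K_k$ lifts to $X$ up to homotopy. Hence $f_k\circ h$ is surjective on fundamental groups.

Proposition \ref{prop:smooth} with $\epsilon=1/k$ gives metrics $g_k$ and $1$-Lipschitz maps $q_k\colon M_k\to K_k$ with $(q_k)_\#\bb{M_k}=z_k$. We can embed $X$, the $K_k$ and the $M_k$ isometrically in $l^\infty$ so that the displacements of $P_k$ and $q_k$ tend to $0$ uniformly. As $q_k(M_k)$ is $1/k$-dense in $K_k$, this gives (1).

We have $(q_k)_*\vol_{g_k}\ge\nu_k$ and $\vol(M_k)\le\mass(z_k)+1/k$. Since $\nu_k$ converges weakly to $\Ha^n$ on $X$, whose total mass is $V$, this gives (2). Both $T$ and $\bb{M_k}$ are pushed to $z_k$ by $1$-Lipschitz maps whose displacement tends to $0$. So (3) follows from the homotopy formula in Section \ref{sec:currents}.

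Finally, by Lohkamp's theorem \cite{lohkamp}, metrics of negative Ricci curvature are $C^0$-dense among all metrics on a closed manifold of dimension at least three. In Proposition \ref{prop:smooth} we may therefore replace $g$ by a slightly larger metric of negative Ricci curvature.
\end{proof}

\appendix
\section{An example}\label{sec:example}
Here we prove Theorem \ref{thm:example}. We construct a two-dimensional ENR in which the fundamental cycles modulo different primes have disjoint supports. The pieces are those of Pontryagin's surfaces. Related combinations of such pieces occur in the constructions of exotic retracts by Borsuk \cite{borsuk} and Dranishnikov \cite{dranishnikov}.

\subsection*{Construction}
Choose integers $q_k\ge2$ such that, for any two distinct primes $p$ and $p'$, there is $k$ with $p\mid q_k$ and $p'\mid q_k+1$. Let $Y_0$ be a triangulated $2$-sphere. Given a finite $2$-complex $Y_k$ with $1$-skeleton $\Gamma$, form $Y_{k+1}$ from $\Gamma\times[0,1]$ by adding, for each triangle $\Delta$ of $Y_k$,
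\begin{itemize}
\item an annulus $S^1\times[0,1]$;
\item for $i=0,1$, the mapping cylinder $Z_{\Delta,i}$ of a covering $\partial\Delta\times\{i\}\to S^1\times\{i\}$ of degree $q_k+i$, where both coverings send a fixed vertex $v$ of $\Delta$ to the base point $*$;
\item a square, attached along $\{v\}\times[0,1]$, $\{*\}\times[0,1]$ and the two cylinder lines at $v$.
\end{itemize}
Define $\pi_k\colon Y_{k+1}\to Y_k$ to be the projection on $\Gamma\times[0,1]$. Over $\Delta$ it sends the annulus to the barycenter, the cylinder lines to radial segments, and the square to the radial segment at $v$. The two \emph{sheets} $(\Gamma\times\{i\})\cup\bigcup_\Delta Z_{\Delta,i}$, $i=0,1$, are disjoint.

Triangulate $Y_{k+1}$ so that the sheets and the preimages of simplices are subcomplexes, and so that the images of its simplices in $Y_0,\dots,Y_{k+1}$ have diameter at most $2^{-k}$. Let $Y$ be the inverse limit, with projections $\rho_k\colon Y\to Y_k$. It is compact and $\dim Y\le2$.

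\subsection*{The space $Y$ is an ENR}
The preimage of every simplex under $\pi_k$ is contractible. This is clear for vertices and edges. For a triangle, the preimage is a $2$-complex with Euler characteristic $1$ and fundamental group $\langle c\mid c^{q_k}=c^{q_k+1}\rangle=1$. It follows that $\pi_k^{-1}(A)\to A$ is a homotopy equivalence for every subcomplex $A$.

Let $B\subset E$ be compact metric spaces, let $b\colon B\to\rho_k^{-1}(A)$ be continuous, and let $F_k\colon E\to A$ extend $\rho_k\circ b$. Contractible finite complexes are absolute retracts. So, by induction over simplices, there are extensions $F_{l+1}\colon E\to Y_{l+1}$ of $\rho_{l+1}\circ b$, for $l\ge k$, that map $F_l^{-1}(\sigma)$ into $\pi_l^{-1}(\sigma)$ for every simplex $\sigma$. Their projections to each $Y_j$ converge uniformly. The limit is an extension $F\colon E\to\rho_k^{-1}(A)$ of $b$, with $\rho_k\circ F$ homotopic to $F_k$.

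Take $A$ to be a closed star, $b$ the identity of $\rho_k^{-1}(A)$, and $E$ the cone over this set. We see that preimages of closed stars are contractible. They provide arbitrarily small neighborhoods of each point, so $Y$ is an ENR. Taking spheres and balls for $E$ shows that $\rho_0$ is a homotopy equivalence.

\subsection*{The volume is infinite}
For a prime $p$, let $z_{p,k}$ be the unique $2$-cycle modulo $p$ in $Y_k$ that projects to the fundamental cycle of $Y_0$. Since preimages of subcomplexes are homotopy equivalent to them, $\spt z_{p,k+1}\subset\pi_k^{-1}(\spt z_{p,k})$.

If $p\mid q_k+i$, then the boundary of $Z_{\Delta,i}$ modulo $p$ is $\partial\Delta\times\{i\}$. Replacing each $\Delta$ in $z_{p,k}$ by $Z_{\Delta,i}$ then gives $z_{p,k+1}$, which thus lies in the $i$-th sheet. By the choice of the $q_k$, for any $m$ distinct primes the supports of the cycles $z_{p,k}$ are pairwise disjoint when $k$ is large.

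Fix such a $k$, and put $X=Y\times(S^1)^{n-2}$ and $N=Y_0\times(S^1)^{n-2}$, with a Riemannian metric on $N$. The $m$ compact sets
\[
E_p=\rho_k^{-1}(\spt z_{p,k})\times(S^1)^{n-2}
\]
are pairwise disjoint. By continuity of \v Cech cohomology, the projection $X\to N$ induces a non-zero map $H^n(N;\Z/p)\to H^n(E_p;\Z/p)$. In particular $\dim X=n$.

Now give $X$ any metric. The projection is homotopic to a $\Lambda$-Lipschitz map $\varphi\colon X\to N$, for some $\Lambda$ independent of $m$. Proper closed subsets of $N$ have no cohomology in degree $n$, so $\varphi(E_p)=N$ for each $p$. Therefore $\Ha^n(X)\ge m\Lambda^{-n}\vol(N)$. Since $m$ is arbitrary, $\Ha^n(X)=\infty$. \qed

\begin{thebibliography}{99}

\bibitem{alattar-tadman} M. Alattar and L. Tadman, \emph{Regularity of resolutions and limits of manifolds with a uniform contractibility function}, arXiv:2507.17557.

\bibitem{ak} L. Ambrosio and B. Kirchheim, \emph{Currents in metric spaces}, Acta Math. 185 (2000).

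\bibitem{bmw} G. Basso, D. Marti and S. Wenger, \emph{Geometric and analytic structures on metric spaces homeomorphic to a manifold}, arXiv:2303.13490.

\bibitem{borsuk} K. Borsuk, \emph{Theory of retracts}, PWN, Warsaw, 1967.

\bibitem{bredon} G. E. Bredon, \emph{Sheaf theory}, second edition, Springer, 1997.

\bibitem{bfm} J. Bryant, S. Ferry and W. Mio, \emph{$UV^k$-mappings on homology manifolds}, Algebr. Geom. Topol. 13 (2013).

\bibitem{bfmw} J. Bryant, S. Ferry, W. Mio and S. Weinberger, \emph{Topology of homology manifolds}, Ann. of Math. (2) 143 (1996); erratum, 2024.

\bibitem{dranishnikov} A. N. Dranishnikov, \emph{Homological dimension theory}, Russian Math. Surveys 43 (1988).

\bibitem{eilenberg-harrold} S. Eilenberg and O. G. Harrold, \emph{Continua of finite linear measure I}, Amer. J. Math. 65 (1943).

\bibitem{ferry-okun} S. Ferry and B. Okun, \emph{Approximating topological metrics by Riemannian metrics}, Proc. Amer. Math. Soc. 123 (1995).

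\bibitem{gpw} K. Grove, P. Petersen and J.-Y. Wu, \emph{Geometric finiteness theorems via controlled topology}, Invent. Math. 99 (1990); erratum, 104 (1991).

\bibitem{heinonen-rickman} J. Heinonen and S. Rickman, \emph{Geometric branched covers between generalized manifolds}, Duke Math. J. 113 (2002).

\bibitem{hurewicz-wallman} W. Hurewicz and H. Wallman, \emph{Dimension theory}, Princeton University Press, 1941.

\bibitem{ivanov} S. V. Ivanov, \emph{Gromov--Hausdorff convergence and volumes of manifolds}, St. Petersburg Math. J. 9 (1998).

\bibitem{lohkamp} J. Lohkamp, \emph{Curvature $h$-principles}, Ann. of Math. (2) 142 (1995).

\bibitem{marti-soultanis} D. Marti and E. Soultanis, \emph{Characterization of metric spaces with a metric fundamental class}, arXiv preprint, 2024.

\bibitem{quinn87} F. Quinn, \emph{An obstruction to the resolution of homology manifolds}, Michigan Math. J. 34 (1987).

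\bibitem{quinn06} F. Quinn, \emph{Problems on homology manifolds}, Geom. Topol. Monogr. 9 (2006).

\bibitem{sormani-wenger} C. Sormani and S. Wenger, \emph{The intrinsic flat distance between Riemannian manifolds and other integral current spaces}, J. Differential Geom. 87 (2011).

\bibitem{szpilrajn} E. Szpilrajn, \emph{La dimension et la mesure}, Fund. Math. 28 (1937).

\bibitem{walsh} J. J. Walsh, \emph{Monotone and open mappings on manifolds I}, Trans. Amer. Math. Soc. 209 (1975).

\bibitem{white} B. White, \emph{Existence of least-area mappings of $N$-dimensional domains}, Ann. of Math. (2) 118 (1983).

\end{thebibliography}

\end{document}
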